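\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3.4cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\tor}{\mathbb{T}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ave}{\mathbb{E}}
\newcommand{\ee}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[A lower bound for the density Hales--Jewett numbers]{The density Hales--Jewett numbers grow faster than doubly exponentially}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathrm{DHJ}(k,\delta)$ denote the least dimension from which on every subset of $\{1,\dots,k\}^n$ of density at least $\delta$ contains a combinatorial line. How large is this number when the density is fixed and the alphabet grows? We show that for every fixed $0<\delta<1$
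\[ \mathrm{DHJ}(k,\delta)\geq 2^{2^{k^{2-o(1)}}}. \]
The construction still gives a doubly exponential bound at density $1-O(\log^4k/k)$, whereas $\mathrm{DHJ}(k,\delta)=1$ for $\delta>1-1/k$. The same lower bounds hold for the probabilistic version of the theorem and for corners in integer grids.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction} \label{s1}

\subsection{Motivation/Overview}

Let $A$ be an alphabet with $k\geq 2$ letters. A \emph{combinatorial line} of $A^n$ is obtained by choosing a nonempty set of coordinates, called wildcards, and fixing a letter in each of the other coordinates. It consists of the $k$ words which result from writing one and the same letter in all the wildcards.

Furstenberg and Katznelson \cite{FK} proved that for every $0<\delta\leq 1$ there is a least positive integer $\mathrm{DHJ}(k,\delta)$ such that, for $n\geq\mathrm{DHJ}(k,\delta)$, every subset of $A^n$ of density at least $\delta$ contains a combinatorial line. Their theorem can also be phrased for \emph{stochastic processes}, that is, families $\langle D_t:t\in A^n\rangle$ of events in a probability space. If $\pp(D_t)\geq\delta$ for all $t$ and $n$ is large, then the events indexed by some line have an intersection of positive probability. As in the work of Dodos and Tyros \cite{DT}, we write $\mathrm{PHJ}(k,\delta)$ for the corresponding threshold.

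The growth of these numbers is a central problem of density Ramsey theory. It is the problem behind the structure theorem of \cite{DT}, and its most obscure aspect is the dependence on $k$.

\subsubsection{Upper bounds}

Polymath's proof \cite{P2} gives bounds of Ackermann type in $k$. A program for improving them is described in \cite[Section 4]{DT}, and a recent preprint of Shelah \cite{Sh} announces a bound in the class $\mathcal{E}^5$ of Grzegorczyk's hierarchy. For $k=3$, Bhangale, Khot, Liu and Minzer \cite{BKLM} obtained a tower of bounded height.

\subsubsection{Lower bounds}

For fixed $k$ and $\delta\to0$, Polymath \cite[Theorem 1.3]{P1} derived a quasi-polynomial lower bound from the progression-free sets of Behrend \cite{Be} and Rankin \cite{Ra}. For fixed $\delta$ and $k\to\infty$ one can use colorings, because $\mathrm{DHJ}(k,1/r)$ is at least the Hales--Jewett number for $r$ colors. Berlekamp's colorings \cite{Ber} give a bound which is exponential in $k$ for $r=2$, and a theorem of Fox and Hunter on van der Waerden numbers gives a superexponential bound for $r\geq3$. We refer to \cite{Mo} for a recent account. Colorings give no direct information at densities above $1/2$.

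\subsection{The main result}

We show that the density Hales--Jewett numbers are much larger than these bounds suggest, even at densities close to $1$.

\begin{thm} \label{main}
There exist absolute constants $c,C>0$ with the following property. Let $k\geq 2$ and $n\geq 1$ be integers, and let $\ee$ be a real number, such that
\begin{equation} \label{range}
\frac{C\log^4k}{k}\leq\ee<1 \quad\text{and}\quad n\leq 2^{2^{c\ee k^2/\log^4k}}.
\end{equation}
Then for every set $A$ with $|A|=k$ there is a stochastic process $\langle D_t:t\in A^n\rangle$ such that
\begin{enumerate}
\item[(i)] $\pp(D_t)\geq1-\ee$ for every $t\in A^n$, and
\item[(ii)] $\bigcap_{t\in L}D_t=\emptyset$ for every combinatorial line $L$ of $A^n$.
\end{enumerate}
Consequently, both $\mathrm{PHJ}(k,1-\ee)$ and\, $\mathrm{DHJ}(k,1-\ee)$ exceed\, $2^{2^{c\ee k^2/\log^4k}}$.
\end{thm}

Thus there is no upper bound of the form $2^{2^{O(k)}}$ at any fixed density $\delta<1$. The other end of the range in \eqref{range} exhibits an abrupt transition. Trivially $\mathrm{DHJ}(k,1-\ee)=1$ when $\ee<1/k$, and increasing $\ee$ by a polylogarithmic factor already makes this number at least doubly exponential in $k$.

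Our event $D_t$ depends only on the number of occurrences of each letter in $t$. For this reason we also obtain a lower bound in the multidimensional Szemer\'edi theorem.

\begin{cor} \label{cor}
Let $k,n,\ee$ be as in \eqref{range}. Then some subset of $\{1,\dots,n\}^{k-1}$ of density at least $1-\ee$ contains no set of the form $\{y,y+de_1,\dots,y+de_{k-1}\}$ with $d\neq0$.
\end{cor}

\subsection{Outline of the argument}

Counting letters turns a line with $d$ wildcards into a \emph{corner} $\{x-de_a:a\in A\}$ in $\zz^A$. Suppose that several vertices of the corner can agree on a short list of frequencies, and that $d\alpha$ is far from the integers for some member $\alpha$ of the list. Then it is easy to find a sparse set which contains one of these vertices. All the work goes into producing such a list. We split $A$ into $m$ groups, where $m\approx\ee k/\log^4k$, and proceed in three steps.

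The first step is \emph{amplification} (Section \ref{s3}). We start with the frequency $1/(2n)$, which registers $d$ only at a precision of about $\log n$ digits. By expanding the square of a Euclidean norm, we divide the required number of digits by $2^{\Omega(k)}$. The price is that one group may cease to agree with the others. We repeat this $m/2$ times and end with lists of exponential length. This step descends from Behrend's construction, in the toral form of Green and Wolf \cite{GW}, and from Rankin's iteration of it.

The second step is \emph{sampling} (Section \ref{s4}). We replace a list of length $N$ by a much shorter one, chosen according to $O(\log N)$ coordinates of the point. Although $d$ may depend on the sample, every $d$ which escapes it forces some vertex of the corner into a set of negligible probability. The proof uses stopped Riesz products. It is an analytic relative of the telescoping protocol of Grolmusz \cite{Gr}; protocols of that kind were applied to corners over $\mathbb{F}_2^n$ by Ada, Chattopadhyay, Fawzi and Nguyen \cite{ACFN}. The link between multiparty protocols and corners is due to Chandra, Furst and Lipton \cite{CFL}, and for combinatorial lines see \cite{Shr}. The important feature of our version is that it costs essentially no density, so we can use it exponentially many times.

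In the last step (Section \ref{s5}) we merge and sample repeatedly until each group holds one short list. A single sparse set then serves all the groups at once.

\section{Combinatorial background} \label{s2}

\subsection{Lists}

We write $[m]\coloneqq\{1,\dots,m\}$ and $\tor\coloneqq\mathbb{R}/\zz$, and $\log$ denotes the natural logarithm. A \emph{list of length $N$} is an element $\theta$ of $\tor^N$. By $\|\theta\|$ we denote the largest distance of an entry of $\theta$ from $0$. If $d\in\zz$ and $v\in\zz^N$, then $d\theta\in\tor^N$ and $v\cdot\theta\in\tor$ are well defined. Integer parts $\lfloor\cdot\rfloor$ and fractional parts $\{\cdot\}$ of vectors are taken entrywise.

\begin{defn}
A list $\theta$ \emph{detects} an integer $d$ if\, $\|d\theta\|\geq1/6$.
\end{defn}

Adding entries to a list preserves detection. We pad lists with zeros whenever a prescribed length is needed.

\subsection{Concentration}

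We use two standard inequalities (see \cite[Chapter 2]{BLM}). Let $X_1,\dots,X_K$ be independent real random variables, let $X$ be their sum, and let $u>0$. If each $X_i$ takes values in $[-1,1]$, then Hoeffding's inequality gives
\begin{equation} \label{hoeffding}
\pp(X-\ave X\geq uK)\leq e^{-Ku^2/2}.
\end{equation}
If $|X_i-\ave X_i|\leq T$ and $\mathrm{Var}(X_i)\leq T$ for every $i$, and if $u\leq K$, then Bernstein's inequality gives
\begin{equation} \label{bernstein}
\pp(|X-\ave X|\geq u)\leq 2\exp\Big(-\frac{u^2}{2KT+2Tu/3}\Big)\leq 2\exp\Big(-\frac{u^2}{3KT}\Big).
\end{equation}

\subsection{Corners}

Let $(e_a)_{a\in A}$ be the standard basis of $\zz^A$, and set
\[ H\coloneqq\Big\{p\in\zz^A:\sum_{a\in A}p_a=0\Big\}. \]
Every $x\in\zz^A\setminus H$ determines a \emph{corner}. Its \emph{difference} is $d\coloneqq\sum_{a\in A}x_a$, and its \emph{vertices} are the points
\[ x^a\coloneqq x-de_a\in H \qquad (a\in A). \]
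Both results of the introduction follow from the next theorem.

\begin{thm} \label{tech}
There exist absolute constants $k_0,C_1\geq1$ with the following property. Let $|A|=k\geq k_0$, let $m$ be a power of $2$, and let $n$ be a positive integer, such that
\begin{equation} \label{techrange}
4\leq m\leq\frac{k}{\log^4k}\quad\text{and}\quad n\leq2^{2^{mk/10^5}}.
\end{equation}
Then there is a stochastic process $\langle E_p:p\in H\rangle$ such that $\pp(E_p)\geq1-C_1m(\log^4k)/k$ for every $p\in H$, and $\bigcap_{a\in A}E_{x^a}=\emptyset$ for every corner whose difference satisfies $1\leq|d|\leq n$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}, assuming Theorem \ref{tech}]
Take $C\geq4C_1$ so large that \eqref{range} forces $k\geq k_0$, and set $c\coloneqq10^{-5}/(2C_1)$. Let $m$ be the largest power of $2$ not exceeding $\ee k/(C_1\log^4k)$. Then \eqref{techrange} holds, and Theorem \ref{tech} provides events $E_p$ of probability at least $1-\ee$.

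Fix $a_0\in A$. For $t\in A^n$ let $\nu(t)\in\zz^A$ record how many times each letter occurs in $t$, and set $D_t\coloneqq E_{ne_{a_0}-\nu(t)}$. Consider a line with $d$ wildcards whose fixed letters are counted by $\nu$. The map $t\mapsto ne_{a_0}-\nu(t)$ sends it onto the vertices of the corner determined by $x=ne_{a_0}-\nu$, which has difference $d\in[n]$. This proves (i) and (ii). The random set $\{t\in A^n:D_t\text{ occurs}\}$ never contains a line, and its expected density is at least $1-\ee$. This gives the assertion about $\mathrm{DHJ}(k,1-\ee)$.

For the corollary, identify $H$ with $\zz^{k-1}$ by deleting the coordinate $a_0$. The set $\{y,y+de_1,\dots,y+de_{k-1}\}$ is then the vertex set of a corner of difference $-d$. We conclude by the same averaging over $[n]^{k-1}$.
\end{proof}

\subsection{Standing notation} \label{standing}

From now on $A,k,m,n$ are as in Theorem \ref{tech}, and $k$ is sufficiently large. We set
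\begin{equation} \label{param}
g\coloneqq m/2,\qquad s\coloneqq\lfloor k/m\rfloor,\qquad h\coloneqq2^{\lfloor k/10^4\rfloor},\qquad \gamma\coloneqq2^{-3k}.
\end{equation}
By \eqref{techrange},
\begin{equation} \label{sizes}
s\geq\frac{k}{2m}\geq\frac{\log^4k}{2},\qquad (m+2)^g\leq e^{k/\log^3k},\qquad n\leq2^{(h/8)^g}.
\end{equation}
We fix a partition of $A$ into \emph{groups} $A_1,\dots,A_m$, each of size at least $s$. For $J\subseteq[m]$ we write $A_J\coloneqq\bigcup_{j\in J}A_j$. For $p\in\zz^A$ we set
\[ z_j(p)\coloneqq\sum_{a\in A_j}p_a \quad\text{and}\quad z(p)\coloneqq\big(z_1(p),\dots,z_m(p)\big). \]
If $x$ determines a corner of difference $d$ and $a\in A_i$, then
\begin{equation} \label{groupsums}
z_i(x^a)=z_i(x)-d \quad\text{and}\quad z_j(x^a)=z_j(x)\ \text{ for } j\neq i.
\end{equation}
In particular, $z(x^a)$ depends only on the group of $a$.

\section{Amplification} \label{s3}

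\subsection{A tree of lists}

A \emph{node of level $\ell$}, where $0\leq\ell\leq g$, is a sequence $\sigma$ of length $\ell$ with entries in $\{*,0,1,\dots,m\}$. Let $J(\sigma)$ be the set of those $j\in[m]$ which do not occur in $\sigma$. Note that $|J(\sigma)|\geq g$. Set
\[ M_\ell\coloneqq3k(h/8)^{g-\ell}\quad(0\leq\ell\leq g) \qquad\text{and}\qquad Q_\ell\coloneqq2^{M_{\ell+1}/2}\quad(0\leq\ell<g). \]
Let $\rho_0,\dots,\rho_{g-1}$ be independent uniformly distributed elements of $\tor$.

For every $p\in H$ and every node $\sigma$ we define a random list $\theta_\sigma(p)$ of length $h$. At level $0$ all its entries are equal to $1/(2n)$. If $\sigma$ has level $\ell<g$, then we set
\[ c_{\sigma,j}(p)\coloneqq\{z_j(p)\theta_\sigma(p)+\rho_\ell\}\in[0,1)^h\quad(j\in[m]), \qquad c_{\sigma,0}(p)\coloneqq\sum_{j=1}^mc_{\sigma,j}(p), \]
where $\rho_\ell$ is added to every entry. The lists at the children of $\sigma$ are $\theta_{\sigma*}(p)\coloneqq\theta_\sigma(p)$ and
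\begin{equation} \label{child}
\theta_{\sigma j}(p)\coloneqq\Big(\big\lfloor Q_\ell^{\,i}\,c_{\sigma,j}(p)\big\rfloor\cdot\theta_\sigma(p)\Big)_{i=0}^{h-1}\qquad(0\leq j\leq m).
\end{equation}
All these lists depend on $p$ only through $z(p)$.

Let $R_p$ be the event that $c_{\sigma,j}(p)\in(\gamma,1-\gamma)^h$ for every node $\sigma$ of level less than $g$ and every $j\in[m]$. A list of level $\ell$ is independent of $\rho_\ell$, so each entry of $c_{\sigma,j}(p)$ is uniformly distributed in $[0,1)$. By \eqref{param} and \eqref{sizes},
\begin{equation} \label{Rp}
1-\pp(R_p)\leq(m+2)^g\,mh\cdot2\gamma\leq2^{-k}.
\end{equation}

\subsection{The main property of the tree}

\begin{prop} \label{amp}
Let $x$ determine a corner of difference $d$ with $1\leq|d|\leq n$, and assume that $R_{x^a}$ occurs for every $a\in A$. Then there is a level $\ell\in\{0,\dots,g\}$ with the following properties.
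\begin{enumerate}
\item[(a)] For every node $\sigma$ of level $\ell$, the list $\theta_\sigma(x^a)$ takes the same value, denoted by $\theta_\sigma$, for all $a\in A_{J(\sigma)}$.
\item[(b)] For some node $\sigma$ of level $\ell$ we have $\|d\theta_\sigma\|\geq\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume, towards a contradiction, that (b) fails at every level which satisfies (a).

We first show that all levels satisfy (a). This is clear for level $0$. Suppose that level $\ell<g$ satisfies (a), and let $\sigma$ be a node of this level. Since (b) fails, $d\theta_\sigma$ has a representative $\lambda\in(-\gamma,\gamma)^h$. Set
\begin{equation} \label{uj}
u_j\coloneqq\{z_j(x)\theta_\sigma+\rho_\ell\}\quad(j\in[m]), \qquad u_0\coloneqq u_1+\dots+u_m-\lambda.
\end{equation}
Let $i\in J(\sigma)$ and $a\in A_i$. By \eqref{groupsums}, we have $c_{\sigma,j}(x^a)=u_j$ for $j\in[m]\setminus\{i\}$. The vector $c_{\sigma,i}(x^a)+\lambda$ is congruent to $u_i$ modulo $\zz^h$, and it lies in $(0,1)^h$ because $R_{x^a}$ occurs. Hence it equals $u_i$, and so $c_{\sigma,0}(x^a)=u_0$. To summarize,
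\begin{equation} \label{agree}
c_{\sigma,j}(x^a)=u_j\quad\text{whenever } 0\leq j\leq m \text{ and } a\in A_{J(\sigma j)}.
\end{equation}
By \eqref{child}, level $\ell+1$ satisfies (a). We also see from \eqref{agree} that $u_0,\dots,u_m\in[0,m]^h$.

Next we show, by induction on $\ell$, that some node $\sigma$ of level $\ell$ satisfies
\begin{equation} \label{progress}
\|d\theta_\sigma\|\geq2^{-M_\ell}.
\end{equation}
For $\ell=g$ this is (b), which is the desired contradiction. For $\ell=0$ it follows from \eqref{sizes}, since $\|d/(2n)\|\geq1/(2n)\geq2^{-M_0}$.

Let $\sigma$ be a node of level $\ell<g$ satisfying \eqref{progress}, and write $M\coloneqq M_{\ell+1}\geq 3k$ and $Q\coloneqq Q_\ell$. If $\|d\theta_\sigma\|\geq2^{-M}$, then the child $\sigma*$ is as required. So assume that all entries of $\lambda$ are less than $2^{-M}$ in absolute value. By \eqref{uj},
\[ \sum_{j=1}^mu_j\cdot\lambda-u_0\cdot\lambda=\lambda\cdot\lambda\geq2^{-2M_\ell}=2^{-hM/4}. \]
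Therefore, for some $j\in\{0,\dots,m\}$, the number $\tau\coloneqq|u_j\cdot\lambda|$ satisfies
\[ \frac{2^{-hM/4}}{m+1}\leq\tau\leq hm2^{-M}\leq\frac12. \]
Since $Q^h\tau\geq2^{hM/4}/(m+1)\geq1$, there is a least $i\in\{0,\dots,h-1\}$ with $Q^i\tau\geq1/(2Q)$. For this $i$ we also have $Q^i\tau\leq1/2$. By \eqref{child} and \eqref{agree}, the entry of $d\theta_{\sigma j}$ with index $i$ is congruent to $\lfloor Q^iu_j\rfloor\cdot\lambda$. This number differs from $Q^iu_j\cdot\lambda$ by at most $h2^{-M}$. Thus
\[ \|d\theta_{\sigma j}\|\geq\frac1{2Q}-h2^{-M}=\big(2^{M/2-1}-h\big)2^{-M}\geq2^{-M}, \]
and the induction is complete.
\end{proof}

\section{Sampling} \label{s4}

The result of this section does not depend on the standing notation. It assigns to a long list $\alpha$ and a point $y$ a short random list $S(\alpha,y)$. The point of the statement is that the event $G(\alpha,y)$ does not involve $d$.

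\begin{prop} \label{sample}
There is an absolute constant $C_0$ with the following property. Let $N\geq2$ be an integer, let $0<\eta<1$, and let $B$ be a finite set with $|B|\geq250\log N$. Then there exist a positive integer
\[ L\leq C_0\,(\log N)^2\log(N/\eta) \]
and a probability space which carries, for every $\alpha\in\tor^N$ and $y\in\zz^B$, a random list $S(\alpha,y)$ of length $L$ and an event $G(\alpha,y)$. These are jointly measurable in $\alpha$ and the sample point, and they satisfy the following.
\begin{enumerate}
\item[(i)] We have $\pp\big(G(\alpha,y)\big)\geq1-\eta$.
\item[(ii)] Let $d\in\zz$ be detected by $\alpha$. If $G(\alpha,y)$ occurs, and $G(\alpha,y-de_b)$ occurs for every $b\in B$, then $S(\alpha,y)$ detects $d$.
\end{enumerate}
\end{prop}

\subsection{Spreading one large entry}

We first pass to a list in which a constant proportion of the entries witness detection.

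\begin{fact} \label{code}
Let $N\geq2$ and $K\coloneqq1500N^2$. There exist $v_1,\dots,v_K\in\zz^N$ such that
\[ \frac1K\sum_{i=1}^K\cos(2\pi v_i\cdot\zeta)\leq\frac14 \]
for every $\zeta\in\tor^N$ with $\|\zeta\|\geq1/6$.
\end{fact}

\begin{proof}
Choose the vectors $v_i$ independently and uniformly from $\{0,\dots,35\}^N$. If $\|\zeta\|\geq1/6$, then summing a geometric series in a suitable coordinate gives
\[ |\ave\, e^{2\pi\sqrt{-1}\,v_i\cdot\zeta}|\leq\frac{1}{36\sin(\pi/6)}\leq\frac1{12}. \]
By \eqref{hoeffding}, the average in the statement exceeds $1/6$ with probability at most $e^{-K/288}$. Since $(3000N)^Ne^{-K/288}<1$, we can fix the vectors so that the average is at most $1/6$ for all such $\zeta$ whose entries are multiples of $1/(3000N)$. Rounding an arbitrary $\zeta$ to the nearest point of this grid preserves the condition $\|\zeta\|\geq1/6$. It changes each cosine by at most $2\pi\cdot35/6000<1/12$.
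\end{proof}

\subsection{Proof of Proposition \ref{sample}}

Let $K$ and $v_1,\dots,v_K$ be as in Fact \ref{code}, and set
\[ w\coloneqq\lceil120\log N\rceil,\qquad L\coloneqq\lceil2400w^2\log(4w/\eta)\rceil,\qquad T\coloneqq2K/L. \]
Then $L$ obeys the stated bound, and $T\leq K$. Since $2w\leq|B|$, we may select distinct elements $a_1,b_1,\dots,a_w,b_w$ of $B$. Let $\omega_{ij}$, for $i\in[K]$ and $j\in[w]$, be independent uniformly distributed elements of $\tor$.

\subsubsection{The construction}

Fix $\alpha\in\tor^N$ and set $\beta_i\coloneqq v_i\cdot\alpha$. For $y\in\zz^B$ define
\[ Y_{ij}(y)\coloneqq\cos2\pi\big((y_{a_j}-y_{b_j})\beta_i+\omega_{ij}\big). \]
We form the Riesz product $\prod_j(1+Y_{ij}(y))$ and stop it as soon as it reaches $T$. That is, we set $Z_{i0}(y)\coloneqq1$ and $Z_{ij}(y)\coloneqq Z_{i,j-1}(y)+\Delta_{ij}(y)$, where
\begin{equation} \label{Delta}
\Delta_{ij}(y)\coloneqq \mathbf{1}_{\{Z_{i,j-1}(y)<T\}}\,Z_{i,j-1}(y)\,Y_{ij}(y).
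\end{equation}
For fixed $y$ the sequences $(Z_{ij}(y))_{j=0}^w$, for $i\in[K]$, are independent nonnegative martingales of mean $1$. Set
\[ F_j(y)\coloneqq\sum_{i=1}^K\Delta_{ij}(y) \quad\text{and}\quad I(y)\coloneqq\{i\in[K]:Z_{iw}(y)\geq T\}. \]
Let $G(\alpha,y)$ be the event that
\begin{equation} \label{good}
|F_j(y)|\leq\frac{K}{20w}\ \text{ for every } j\in[w], \quad\text{and}\quad \sum_{i\notin I(y)}Z_{iw}(y)\leq\frac K{20}.
\end{equation}
On this event we have
\begin{equation} \label{mass}
\sum_{i=1}^KZ_{iw}(y)=K+\sum_{j=1}^wF_j(y)\leq\frac{21}{20}K,
\end{equation}
and so $|I(y)|\leq2K/T=L$. On $G(\alpha,y)$ we let $S(\alpha,y)$ be the list $(\beta_i)_{i\in I(y)}$, padded to length $L$. Outside this event we let it be the zero list.

\subsubsection{Proof of part \emph{(i)}}

Fix $y$ and omit it from the notation. By \eqref{Delta} we have $\ave\Delta_{ij}=0$, $|\Delta_{ij}|\leq T$ and $\ave\Delta_{ij}^2\leq T\,\ave Z_{i,j-1}=T$. Thus \eqref{bernstein}, applied with $u=K/(20w)$, shows that each of the $w$ conditions on $F_1,\dots,F_w$ fails with probability at most
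\[ 2\exp\Big(-\frac{L}{2400w^2}\Big)\leq\frac{\eta}{2w}. \]

For the remaining condition set $X_i\coloneqq Z_{iw}\mathbf{1}_{\{Z_{iw}<T\}}$. If $Z_{iw}<T$, then the product was never stopped. Hence
\[ X_i\leq\sqrt T\,\prod_{j=1}^w\sqrt{1+Y_{ij}}. \]
We have $\ave\sqrt{1+Y_{ij}}=2\sqrt2/\pi<e^{-1/10}$ and $\sqrt T\leq39N$. Therefore
\[ \ave X_i\leq39Ne^{-w/10}\leq39N^{-11}\leq\frac1{40}. \]
Moreover $0\leq X_i\leq T$, so $\mathrm{Var}(X_i)\leq T$. Since $K/40\geq K/(20w)$, the same application of \eqref{bernstein} shows that $\sum_iX_i>K/20$ with probability at most $\eta/(2w)$. In total, $G(\alpha,y)$ fails with probability at most $(w+1)\eta/(2w)\leq\eta$.

\subsubsection{Proof of part \emph{(ii)}}

Set $\kappa_i\coloneqq1-\cos(2\pi d\beta_i)\in[0,2]$. By Fact \ref{code} applied to $\zeta=d\alpha$, we have $\sum_i\kappa_i\geq3K/4$.

The addition formula for the cosine yields
\[ Y_{ij}(y-de_{a_j})+Y_{ij}(y-de_{b_j})=2(1-\kappa_i)Y_{ij}(y). \]
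The quantity $Z_{i,j-1}$ does not depend on the coordinates $a_j$ and $b_j$, so the same identity holds for $\Delta_{ij}$. Summing over $i$, we obtain
\begin{equation} \label{key}
\sum_{i=1}^K\kappa_i\Delta_{ij}(y)=F_j(y)-\frac{F_j(y-de_{a_j})+F_j(y-de_{b_j})}{2}.
\end{equation}
Although the weights $\kappa_i$ may be correlated with $y$ in an arbitrary way, our hypothesis bounds the right-hand side by $K/(10w)$ in absolute value. Summing \eqref{key} over $j$ gives
\[ \sum_{i=1}^K\kappa_iZ_{iw}(y)\geq\sum_{i=1}^K\kappa_i-\frac K{10}\geq\frac{13}{20}K. \]
By \eqref{good}, the indices outside $I(y)$ contribute at most $K/10$ to the left-hand side. Using \eqref{mass}, we conclude that
\[ \sum_{i\in I(y)}\kappa_iZ_{iw}(y)\geq\frac{11}{20}K>\frac12\sum_{i\in I(y)}Z_{iw}(y). \]
Hence $\kappa_i>1/2$ for some $i\in I(y)$. For this index $\|d\beta_i\|>1/6$, and so $S(\alpha,y)$ detects $d$. \qed

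\section{Proof of Theorem \ref{tech}} \label{s5}

\subsection{A sparse set meeting all boxes}

We need one more ingredient, a routine covering argument.

\begin{lem} \label{hit}
Let $L,r$ be positive integers. There is a Borel set $X\subseteq(\tor^L)^r$ of Haar measure at most $5rL/2^r$ with the following property. For all $y_1,\dots,y_r,\zeta\in\tor^L$ with $\|\zeta\|\geq1/6$ there is $\chi\in\{0,1\}^r$ such that $(y_1-\chi_1\zeta,\dots,y_r-\chi_r\zeta)\in X$.
\end{lem}

\begin{proof}
Partition $\tor^L$ into $q\coloneqq6^L$ half-open cubes of side $1/6$, and let $(\tor^L)^r$ carry the product partition into $q^r$ cells. For each $i$, the points $y_i$ and $y_i-\zeta$ lie in different cubes. Hence the $2^r$ points in the statement occupy $2^r$ distinct cells, and there are at most $q^{2r}$ possibilities for this set of cells.

Choose $u\coloneqq\lceil2r(\log q)q^r/2^r\rceil$ cells independently and uniformly. A given set of $2^r$ cells is missed with probability less than $\exp(-u2^r/q^r)\leq q^{-2r}$. So some choice meets all the sets in question. Its union has measure at most $u/q^r\leq(2rL\log6+1)/2^r\leq5rL/2^r$.
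\end{proof}

\subsection{Construction of the process}

Let $r$ be the integer with $s/8<2^r\leq s/4$. We partition each group as
\[ A_j=U_j\cup V_j\cup W_j,\qquad |V_j|=|W_j|=2^r,\qquad |U_j|\geq s/2, \]
and we write $U_J\coloneqq\bigcup_{j\in J}U_j$. The three parts are used in the three steps below, respectively. Each application of Proposition \ref{sample} has its own probability space, which is common to all points $p\in H$. These spaces are independent of each other and of $\rho_0,\dots,\rho_{g-1}$.

\subsubsection{Step 1: merging across groups}

Call $J\subseteq[m]$ \emph{admissible} if $|J|\in\{1,2,4,\dots,g\}$. If $J$ is admissible and $|J|\geq2$, let $J^-$ consist of its $|J|/2$ smallest elements, and let $J^+\coloneqq J\setminus J^-$. Set
\[ N_J\coloneqq\begin{cases}3kh(m+2)^g&\text{if }|J|=g,\\ k^{5|J|}&\text{if }|J|<g.\end{cases} \]
For $|J|\geq2$ we have
\begin{equation} \label{enough}
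|U_{J^+}|\geq|J|s/4\geq250\log N_J.
\end{equation}
If $|J|<g$, this holds because $s\geq5000\log k$. If $|J|=g$, then \eqref{sizes} gives $|J|s/4\geq k/16$, while $250\log N_J\leq k/40+o(k)$.

For every $\ell\in\{0,\dots,g\}$, every admissible $J$ and every $p\in H$ we define a random list $\Phi_{\ell,J}(p)$ of length $N_J$, by downward recursion on $|J|$.

If $|J|=g$, then $\Phi_{\ell,J}(p)$ is the concatenation of the lists $2^i\theta_\sigma(p)$, where $0\leq i<3k$ and $\sigma$ ranges over the nodes of level $\ell$ with $J\subseteq J(\sigma)$.

Suppose that $\Phi_{\ell,J}$ has been defined and that $|J|\geq2$. By \eqref{enough}, we may apply Proposition \ref{sample} with $N=N_J$, $B=U_{J^+}$ and $\eta=4^{-k}$. We set
\[ S_{\ell,J}(p)\coloneqq S\big(\Phi_{\ell,J}(p),p|_{U_{J^+}}\big) \quad\text{and}\quad G_{\ell,J}(p)\coloneqq G\big(\Phi_{\ell,J}(p),p|_{U_{J^+}}\big). \]
Since $\log N_J\leq k$, the list $S_{\ell,J}(p)$ has length $O(k^3)$, hence at most $k^4$.

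For admissible $I$ with $|I|<g$, let $\Phi_{\ell,I}(p)$ be the concatenation of the lists $S_{\ell,J}(p)$ over all admissible $J$ with $J^-=I$. There are at most $k^{|I|}$ such sets $J$, so the length before padding is at most $k^{|I|+4}\leq N_I$.

The recursion shows that, once all random choices are fixed,
\begin{equation} \label{dep1}
\Phi_{\ell,J}(p)\text{ is determined by } z(p) \text{ and the restriction of } p \text{ to } U_{[m]\setminus J}.
\end{equation}

\subsubsection{Step 2: one short list for each group}

For $j\in[m]$ let $\Psi_j(p)$ be the concatenation of $\Phi_{0,\{j\}}(p),\dots,\Phi_{g,\{j\}}(p)$, padded to length $k^6$. Since $|V_j|>s/8\geq1500\log k$, we may apply Proposition \ref{sample} with $N=k^6$, $B=V_j$ and $\eta=k^{-2}$. We set
\[ \alpha_j(p)\coloneqq S\big(\Psi_j(p),p|_{V_j}\big) \quad\text{and}\quad G_j(p)\coloneqq G\big(\Psi_j(p),p|_{V_j}\big). \]
The lists $\alpha_1(p),\dots,\alpha_m(p)$ have a common length $L=O(\log^3k)$. By \eqref{dep1},
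\begin{equation} \label{dep2}
\text{each }\alpha_j(p)\text{ is determined by } z(p) \text{ and the coordinates } p_a \text{ with } a\notin W_1\cup\dots\cup W_m.
\end{equation}

\subsubsection{Step 3: one exceptional set for all groups}

Assign to each $a\in W_1\cup\dots\cup W_m$ a vector $\chi(a)\in\{0,1\}^r$, so that $\chi$ maps every $W_j$ bijectively onto $\{0,1\}^r$. Let $\xi$ be uniformly distributed in $(\tor^L)^r$ and independent of all previous choices. Define
\begin{equation} \label{Xi}
\Xi(p)\coloneqq\xi+\Big(\sum_{j=1}^m\sum_{a\in W_j}\chi_i(a)\,p_a\,\alpha_j(p)\Big)_{i=1}^r\in(\tor^L)^r.
\end{equation}
Let $X$ be the set given by Lemma \ref{hit}. We define $E_p$ to be the event that
\begin{enumerate}
\item[$\bullet$] $R_p$ occurs,
\item[$\bullet$] all the events $G_{\ell,J}(p)$ and $G_j(p)$ occur, and
\item[$\bullet$] $\Xi(p)\notin X$.
\end{enumerate}

\subsection{The probability of $E_p$}

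In each application of Proposition \ref{sample}, the input list is independent of the randomness used in that application. So part (i) of the proposition applies after conditioning on the input. There are at most $(g+1)2^m\leq2^k$ pairs $(\ell,J)$, and $\Xi(p)$ is uniformly distributed. Together with \eqref{Rp}, this yields
\[ 1-\pp(E_p)\leq2^{-k}+2^k4^{-k}+\frac m{k^2}+\frac{5rL}{2^r}. \]
We have $r\leq\log_2k$, $L=O(\log^3k)$ and $2^r\geq k/(16m)$. Hence the right-hand side is at most $C_1m(\log^4k)/k$ for an absolute constant $C_1$.

\subsection{No corner survives}

Let $x$ determine a corner of difference $d$ with $1\leq|d|\leq n$. Assume, towards a contradiction, that for some outcome of the random choices $E_{x^a}$ occurs for every $a\in A$. Let $\ell$ be the level given by Proposition \ref{amp}.

\medskip
\noindent\textsc{Claim 1:} \emph{For every admissible $J$, the list $\Phi_{\ell,J}(x^a)$ takes the same value, denoted by $\Phi_J$, for all $a\in A_J$.}
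\smallskip

For $|J|=g$ this follows from part (a) of Proposition \ref{amp}. Suppose that it holds for a set $J$ with $|J|\geq2$. If $a\in A_{J^-}$, then $x^a$ and $x$ agree on $U_{J^+}$, and so
\begin{equation} \label{common}
S_{\ell,J}(x^a)=S\big(\Phi_J,x|_{U_{J^+}}\big).
\end{equation}
The right-hand side does not depend on $a$. The claim follows by downward induction on $|J|$.

\medskip
\noindent\textsc{Claim 2:} \emph{There is $j\in[m]$ such that $\Phi_{\{j\}}$ detects $d$.}
\smallskip

Let $\sigma$ be as in part (b) of Proposition \ref{amp}, and let $i\geq0$ be least with $2^i\|d\theta_\sigma\|\geq1/4$. Then $i<3k$ and $2^i\|d\theta_\sigma\|\leq1/2$, so $2^i\theta_\sigma$ detects $d$. Hence $\Phi_J$ detects $d$ for any $J\subseteq J(\sigma)$ with $|J|=g$.

It now suffices to show that if $|J|\geq2$ and $\Phi_J$ detects $d$, then so does $\Phi_{J^-}$. Set $y\coloneqq x|_{U_{J^+}}$. By Claim 1, for $a\in A_{J^-}$ the occurrence of $G_{\ell,J}(x^a)$ means that $G(\Phi_J,y)$ occurs. Likewise, for $b\in U_{J^+}$ the occurrence of $G_{\ell,J}(x^b)$ means that $G(\Phi_J,y-de_b)$ occurs. By part (ii) of Proposition \ref{sample}, the list $S(\Phi_J,y)$ detects $d$. By \eqref{common} it is a sublist of $\Phi_{J^-}$, and the claim is proved.

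\medskip
Fix $j$ as in Claim 2. By \eqref{groupsums} and \eqref{dep1}, the list $\Psi_j(x^a)$ takes the same value $\Psi$ for all $a\in A_j$. Note that this covers also its sublists coming from levels other than $\ell$. The list $\Psi$ contains $\Phi_{\{j\}}$, so it detects $d$.

Set $y\coloneqq x|_{V_j}$. The vertices $x^a$ with $a\in W_j$ restrict to $y$ on $V_j$, and for $b\in V_j$ the vertex $x^b$ restricts to $y-de_b$. The event $G_j$ occurs at all these vertices. A last application of part (ii) of Proposition \ref{sample} shows that $\alpha_j(x^a)=S(\Psi,y)$ detects $d$ for every $a\in W_j$.

Finally, by \eqref{groupsums} and \eqref{dep2}, \emph{each} of the lists $\alpha_1(x^a),\dots,\alpha_m(x^a)$ stays constant as $a$ ranges over $W_j$. Denote their values by $\alpha_1,\dots,\alpha_m$. By \eqref{Xi}, there are $y_1,\dots,y_r\in\tor^L$ such that
\[ \Xi(x^a)=\big(y_1-\chi_1(a)\,d\alpha_j,\ \dots,\ y_r-\chi_r(a)\,d\alpha_j\big)\qquad\text{for every } a\in W_j. \]
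We have $\|d\alpha_j\|\geq1/6$ and $\chi(W_j)=\{0,1\}^r$. So Lemma \ref{hit} provides $a\in W_j$ with $\Xi(x^a)\in X$. This contradicts the occurrence of $E_{x^a}$, and Theorem \ref{tech} is proved. \qed

\subsection{Comments}

Theorem \ref{main} does not determine the order of growth of the density Hales--Jewett numbers, and the gap to the upper bounds remains vast. It gives no information when $k$ is fixed and $\delta\to0$. Nor does it directly bound the Hales--Jewett numbers for a fixed number of colors, since we discard the points at which one of the auxiliary events fails.

The exponent $k^{2-o(1)}$ is the product of two quantities, each nearly linear in $k$. The first is the number of rounds of amplification, each of which may cost a group of letters. The second is the logarithm of the length of a list that can be sampled using $k$ letters. Substantially improving either of them would require a new idea. In particular, we do not know whether $\mathrm{DHJ}(k,1/2)$ is triply exponential or larger.

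\begin{thebibliography}{BKLM}

\bibitem[ACFN]{ACFN} A. Ada, A. Chattopadhyay, O. Fawzi and P. Nguyen, \emph{The NOF multiparty communication complexity of composed functions}, Comput. Complexity 24 (2015), 645--694.

\bibitem[Be]{Be} F. A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. USA 32 (1946), 331--332.

\bibitem[Ber]{Ber} E. R. Berlekamp, \emph{A construction for partitions which avoid long arithmetic progressions}, Canad. Math. Bull. 11 (1968), 409--414.

\bibitem[BKLM]{BKLM} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer, \emph{Reasonable bounds for combinatorial lines of length three}, arXiv:2411.15137.

\bibitem[BLM]{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

\bibitem[CFL]{CFL} A. K. Chandra, M. L. Furst and R. J. Lipton, \emph{Multi-party protocols}, Proc. 15th ACM Symposium on Theory of Computing (1983), 94--99.

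\bibitem[DT]{DT} P. Dodos and K. Tyros, \emph{A structure theorem for stochastic processes indexed by the discrete hypercube}, arXiv:1808.10352.

\bibitem[FK]{FK} H. Furstenberg and Y. Katznelson, \emph{A density version of the Hales--Jewett theorem}, J. Anal. Math. 57 (1991), 64--119.

\bibitem[GW]{GW} B. Green and J. Wolf, \emph{A note on Elkin's improvement of Behrend's construction}, in ``Additive Number Theory'', Springer, 2010, 141--144.

\bibitem[Gr]{Gr} V. Grolmusz, \emph{The BNS lower bound for multi-party protocols is nearly optimal}, Inform. and Comput. 112 (1994), 51--54.

\bibitem[Mo]{Mo} Y. Mouhib, \emph{More lower bounds for Hales--Jewett and van der Waerden numbers}, arXiv:2611.22205.

\bibitem[P1]{P1} D. H. J. Polymath, \emph{Density Hales--Jewett and Moser numbers}, in ``An Irregular Mind'', Springer, 2010, 689--753.

\bibitem[P2]{P2} D. H. J. Polymath, \emph{A new proof of the density Hales--Jewett theorem}, Ann. of Math. 175 (2012), 1283--1327.

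\bibitem[Ra]{Ra} R. A. Rankin, \emph{Sets of integers containing not more than a given number of terms in arithmetical progression}, Proc. Roy. Soc. Edinburgh Sect. A 65 (1960/61), 332--344.

\bibitem[Sh]{Sh} S. Shelah, \emph{HJ numbers revisited}, arXiv:2607.14732.

\bibitem[Shr]{Shr} A. Shraibman, \emph{A note on multiparty communication complexity and the Hales--Jewett theorem}, Inform. Process. Lett. 139 (2018), 44--48.

\end{thebibliography}

\end{document}
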